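\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\scl}{Scl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tp}{tp}
\newcommand{\Lang}{\mathcal L}
\newcommand{\Ltwo}{\mathcal L^2}
\newcommand{\Td}{T^d}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\Case}[1]{\par\smallskip\noindent\textsc{Case #1.}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\newtheorem*{proviso}{Proviso}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
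\newtheorem{examples}[lemma]{Examples}
\newtheorem{question}[lemma]{Question}

\title{Derivations, jets, and imaginaries in dense pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A dense pair of fields has imaginaries, such as the cosets of the small
field, which do not come from the large field. We determine all of them, for
dense pairs of o-minimal fields, of d-minimal ordered fields, and of henselian
valued fields of characteristic~$0$. Every imaginary is a geometric object in
the sense of differential geometry, like a form, a connection, or a projective
structure. Objects of arbitrarily high order are needed.

The proof uses partial derivatives relative to the small field. These also
give quantifier elimination for the pair and compute its definable and
algebraic closures. As a consequence, we disprove a conjecture of
J.~Ramakrishnan.
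\end{abstract}

\tableofcontents

\section{Introduction}

A dense pair of models of a theory $T$ of topological fields is a structure
$\pair{B,A}$, where $B\models T$ and $A$ is a proper dense elementary
substructure of~$B$. The theory $\Td$ of such pairs is complete when $T$ is the
theory of real closed fields \cite{robinson}, and more generally when $T$ is
complete and o-minimal \cite{dries98}. Fornasiero \cite{F11} extended this to
all complete theories of fields with an existential matroid, asking that $A$
be closed for the matroid. These works also describe the definable sets, up to
one block of quantifiers over~$A$.

The next step is to describe the quotients of definable sets. There are new
ones, for instance $B/A$. For pairs of algebraically closed fields, Pillay
\cite{pillay07} showed that every imaginary is interalgebraic with an orbit of
the $A$-points of an algebraic group, and Zhu \cite{zhu} has recently proved a
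version of this for pseudofinite fields. These theories are stable or simple.
Less is known in the presence of an ordering or a valuation. Eleftheriou
\cite{eleftheriou} studied the imaginaries of the structure induced on~$A$.
After naming an element outside~$A$, every imaginary has a representative in
its small closure \cite[\S8]{F11}, but this does not say when two
representatives are equivalent. Elimination of imaginaries for $\Td$ is left
open in \cite{F10}, and we know of no solution in the literature, even for real
closed fields.

We solve this problem for all d-minimal ordered or valued fields of
characteristic~$0$ whose definable functions are generically smooth. The
answer has the same form for all of them. Let $x$ be an $n$-tuple independent
over~$A$, and let $C$ be the closure of $Ax$. Then $C$ is the field of germs at
$x$ of $A$-definable functions, and the bases of $C$ over $A$ behave as
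coordinate charts. A \emph{geometric object} on $C$ is a quantity, with values
in $B^{\mathrm{eq}}$, which is given in every chart and which transforms by a
definable law involving finitely many derivatives of the change of chart. Our
main result (Theorem~\ref{thm:main}) is that \emph{every imaginary of
$\pair{B,A}$ has the same stabiliser as some geometric object}. For example,
the coset $b+A$ is the form $\mathrm db$, and the orbit of $b$ under
$\mathrm{PGL}_2(A)$ is the Schwarzian derivative of~$b$.

It follows that $\Td$ eliminates imaginaries in sorts given by such
transformation laws (Corollary~\ref{cor:sorts}). No parameters are added, and
the coding is up to interdefinability. The result is relative to the
imaginaries of~$T$; when $T$ is o-minimal, the values of the objects are tuples
from~$B$. No bound on the number of derivatives suffices
(Proposition~\ref{prop:order}).

We first prove that types in the pair are determined by partial derivatives
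(Theorem~\ref{thm:types}). This gives quantifier elimination for~$\Td$.
Earlier results of this kind, by Delon \cite{delon} and by Cubides Kovacsics,
Estrada, P\'erez, and Rinc\'on \cite{CEPR}, use linear algebra over~$A$, and
they concern fields in which the model-theoretic and the field-theoretic
algebraic closures agree. We also show that the definable closure in the pair
is the closure under derivatives. Ramakrishnan conjectured \cite[\S8]{F11}
that, for $T$ o-minimal, the algebraic closure of a set $X$ in the pair is
generated over $X$ by its elements in~$A$. This is true for real closed fields
and false for $\R_{\mathrm{an}}$ (\S\ref{sec:closure}).

Two tools come from the theory of generic derivations \cite{FK,CP}:
derivations that obey the chain rule for all definable functions, and the idea
of coding a set by the closure of its set of jets. The codes obtained there
depend on the chosen derivation, which is not definable in the pair. The main
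new step here is that every imaginary is carried by a \emph{canonical} field
$C$ as above (Proposition~\ref{prop:support}), so that no such choice has to be
made.

\section{Notations and conventions}

Throughout, $T$ is a complete theory in a language~$\Lang$, which expands the
theory of fields of characteristic~$0$ and has an existential matroid~$\cl$
\cite[\S3]{F11}. We recall what we need of this notion. The operator $\cl$ is a
finitary matroid which contains $\acl$, and $y\in\cl(D)$ is always witnessed by
a formula. We write $\rk$ for its rank, and ``independent'' always refers
to~$\cl$. The dimension of a $D$-definable set is the largest rank over $D$ of
one of its points in a monster model; it does not depend on~$D$. Thus
$y\in\cl(D)$ iff $y$ lies in a $D$-definable set of dimension~$0$.

Let $\Ltwo$ be $\Lang$ with a new unary predicate. The models of $\Td$ are the
pairs $\pair{B,A}$ such that $A\prec B\models T$, $A\neq B$, $A$ is
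$\cl$-closed in~$B$, and $A$ meets every definable subset of $B$ of
dimension~$1$. Fix a $\kappa$-saturated and strongly $\kappa$-homogeneous model
$\pair{B,A}$, with $\kappa>|T|$. ``Small'' means of cardinality less
than~$\kappa$, and ``automorphism'' means automorphism of the pair.

The words ``definable'', ``type'', and ``elementary'', and the symbols $\dcl$,
$\acl$, $\tp$, and $\equiv$, refer to~$\Lang$. For the pair we write
$\Ltwo$-definable, $\dcl^2$, and so on. Lower case letters may denote finite
tuples. We put $\scl(D):=\cl(AD)$.

\begin{fact}[{\cite[\S8]{F11}}]\label{fact:pairs}
The theory $\Td$ is consistent and complete. If $D$ is small, then no definable
subset of $B$ of dimension~$1$ is contained in $\scl(D)$.
\end{fact}

\begin{remark}\label{rem:realise}
Let $D\subseteq E$ be small, and $u$ be independent over~$D$. Then $\tp(u/D)$
is realised by a tuple from $A$ which is independent over~$E$, and also by a
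tuple which is independent over $\scl(E)$.
\end{remark}
\begin{proof}
By induction we may assume that $u$ is a single element. Each set in
$\tp(u/D)$ has dimension~$1$, even after we remove finitely many sets of
dimension~$0$. Apply saturation, together with the density of $A$ or with
Fact~\ref{fact:pairs}.
\end{proof}

\section{Smooth theories}

Assume that $B$ has a $\emptyset$-definable field ordering or non-trivial
valuation, and give $B$ the corresponding topology. Let $U$ be the interval
$(-1,1)$ in the first case, and the maximal ideal in the second. A
\textbf{box} in $B^n$ is a set
\[
N_t:=(c_1+\lambda_1U)\times\dots\times(c_n+\lambda_nU),
\qquad t=(c,\lambda),\quad \lambda_i\neq0 .
\]
A function on an open set is $C^k$ if its partial derivatives of order at most
$k$ exist, are continuous, and do not depend on the order of differentiation,
and if those of order less than $k$ are (totally) differentiable.

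\begin{definition}
The theory $T$ is \textbf{smooth} if the following conditions hold.
\begin{enumerate}
\item[I.] A definable subset of $B$ has dimension~$1$ iff it has non-empty
interior. Those with empty interior have finite Cantor--Bendixson rank, that
is, they become empty after finitely many removals of the isolated points.
\item[II.] For every~$k$, every definable function on a box is $C^k$ on some
smaller box.
\end{enumerate}
\end{definition}

Condition~I holds in the d-minimal structures of \cite[\S9]{F11}. It implies
that $y\in\cl(D)$ iff $y$ is an isolated point of some $D$-definable set.

\begin{examples}
\begin{enumerate}
\item O-minimal expansions of real closed fields are smooth, by $C^k$ cell
decomposition.
\item Definably complete d-minimal expansions of ordered fields are smooth
\cite{F21}. They include the real field with a predicate for $2^{\mathbb Z}$,
and all ultraproducts of o-minimal fields.
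\item Henselian non-trivially valued fields of characteristic~$0$, in the
language of valued fields, are smooth. By \cite{dries89}, they are
algebraically bounded and a definable subset of $B^n$ of dimension $n$ has
interior. This gives Condition~I. It also shows that a definable function
agrees, on some box, with a simple root of a polynomial, and Condition~II
follows from the implicit function theorem.
\end{enumerate}
\end{examples}

\begin{proviso}
From now on, $T$ is smooth.
\end{proviso}

\begin{lemma}\label{lem:box}
Let $D$ be small, and $V$ be a neighbourhood of $b\in B^n$. Then $V$ contains a
tuple independent over $\scl(D)$. Moreover, $b\in N_t\subseteq V$ for some
$t\subset A$ independent over~$D$.
\end{lemma}
\begin{proof}
By Condition~I, every box contains a tuple independent over the parameters of
the box. The set of all $t$ such that $b\in N_t\subseteq V$ contains a box, and
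so does~$V$. Apply Remark~\ref{rem:realise}.
\end{proof}

\begin{lemma}\label{lem:generic}
Let $u\in B^n$ be independent over a set~$D$.
\begin{enumerate}
\item Every $D$-definable set containing $u$ is a neighbourhood of~$u$. If $D$
is small, then all points of some box around $u$ realise $\tp(u/D)$.
\item For every~$k$, a $D$-definable function defined at $u$ is $C^k$ near~$u$.
\item Two $D$-definable functions which agree at $u$ agree near~$u$. If $g$ is
$D$-definable and $g(u)\subset\cl(D)$, then $g$ is constant near~$u$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $X\ni u$ be $D$-definable; we may take $D$ finite. If $n=1$, then the
set of non-interior points of $X$ has dimension at most~$0$, so it does not
contain~$u$. If $u=(u',u_n)$, then $u_n$ is interior to the fibre $X_{u'}$.
Choose $t$ independent over $Du$ with $u_n\in N_t\subseteq X_{u'}$. Then $u'$
is independent over~$Dt$, so by induction $\{v: N_t\subseteq X_v\}$ is a
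neighbourhood of~$u'$. Hence $X$ is a neighbourhood of~$u$. The second
assertion follows by saturation.

(2) Otherwise, by~(1), there is a box near no point of which the function
is~$C^k$. This contradicts Condition~II.

(3) Apply (1), over $D$ and over $\cl(D)$ respectively.
\end{proof}

\begin{lemma}\label{lem:graph}
Let $D$ be small, $u$ be independent over~$D$, $Y$ be $D$-definable, and $w$ be
an isolated point of the fibre~$Y_u$. Then there is a box $V\times N$ around
$(u,w)$ such that:
\begin{enumerate}
\item $Y\cap(V\times N)$ is the graph of the restriction to $V$ of an
$AD$-definable map, which is $C^1$ near~$u$;
\item all points of $Y\cap(V\times N)$ have the same type over~$D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $t\subset A$, independent over~$Du$, with $Y_u\cap N_t=\{w\}$, and put
$N:=N_t$. Then $u$ is independent over~$Dt$. Let $V$ be a box around $u$ whose
points realise $\tp(u/Dt)$. For every $v\in V$, the set $Y_v\cap N$ has exactly
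one point $g(v)$. The map $g$ is $Dt$-definable, and both assertions follow.
\end{proof}

\begin{corollary}\label{cor:onetype}
Let $Y$ be non-empty and definable over a small set~$D$. Then there is a box
$O$ which meets~$Y$, such that all points of $Y\cap O$ have the same type
over~$D$.
\end{corollary}
\begin{proof}
Take a point of $Y$ of maximal rank over~$D$. After permuting the coordinates,
we may assume that an initial segment $u$ of this point is a basis of it
over~$D$. By maximality, every coordinate projection of $Y_u$ has
dimension~$0$. Choose $w_1$ isolated among the first coordinates of the points
of~$Y_u$, then $w_2$ isolated among the second coordinates of those points that
begin with~$w_1$, and so on. Then $w$ is isolated in~$Y_u$, and
Lemma~\ref{lem:graph} applies.
\end{proof}

\section{Derivations}

The next lemma answers a question of \cite[\S8]{F11} in our setting.

\begin{lemma}\label{lem:scl}
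For every~$D$, $\scl(D)=\dcl(AD)$.
\end{lemma}
\begin{proof}
An element of $\cl(AD)$ is an isolated point of an $AD$-definable set. By
Lemma~\ref{lem:box}, it is isolated by an $A$-definable box.
\end{proof}

\begin{definition}
A \textbf{flat} is a set of the form $\scl(D)$; its rank is its rank over~$A$.
A set or a tuple is \textbf{free} if it is independent over~$A$. A
\textbf{chart} of a flat $C$ is a free tuple $x$ such that $C=\scl(x)$.
\end{definition}

Let $x$ be free and $y\in\scl(x)$. By Lemma~\ref{lem:scl}, $y=g(x)$ for some
$A$-definable function~$g$. By Lemma~\ref{lem:generic}, the germ of $g$ at $x$
is determined by~$y$, and it is $C^k$ for every~$k$. So we may define
\[
\frac{\partial y}{\partial x_i}:=(\partial_ig)(x)\in\scl(x).
\]
This value does not change if we enlarge~$x$. Hence, for every free set~$I$, we
have commuting derivations $\partial_i$ on $\scl(I)$, indexed by $i\in I$. The
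construction is invariant under automorphisms, so
$\partial y/\partial x_i\in\dcl^2(x,y)$.

If $z\subset\scl(I)$, and $f$ is $A$-definable and differentiable at~$z$, then
the chain rule gives
\begin{equation}\label{eq:chain}
\partial_i\bigl(f(z)\bigr)=\sum_j(\partial_jf)(z)\,\partial_iz_j .
\end{equation}

\begin{lemma}\label{lem:constants}
If $x$ and $x'$ are charts of the same flat, then the matrix
$\partial x'/\partial x$ is invertible. An element $y$ of $\scl(I)$ is in $A$
iff $\partial_iy=0$ for every $i\in I$.
\end{lemma}
\begin{proof}
For the first assertion, write $x=h(x')$ with $h$ definable over~$A$, and
apply~\eqref{eq:chain}. Elements of $A$ have derivatives~$0$. If
$y\in\scl(x)\setminus A$, with $x\subseteq I$, then $y$ belongs to a chart of
$\scl(x)$, so its derivatives form a row of an invertible matrix.
\end{proof}

The next lemma says that implicit differentiation takes place inside~$T$.

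\begin{lemma}\label{lem:slope}
Let $y\in\cl(v)$. There are $\emptyset$-definable functions~$s_j$, depending
only on $\tp(v,y)$, such that, for every free set $I$ with $v\subset\scl(I)$
and every $i\in I$,
\[
\partial_iy=\sum_js_j(v,y)\,\partial_iv_j .
\]
\end{lemma}
\begin{proof}
Passing to a subtuple, we may assume that $v$ is independent over~$\emptyset$.
Let $Y$ be $\emptyset$-definable, with $y$ isolated in~$Y_v$. At each point
near which $Y$ is the graph of a differentiable function, let the $s_j$ be the
partial derivatives of that function; let them be $0$ elsewhere. They are
$\emptyset$-definable. By Lemma~\ref{lem:graph}, near any realisation of
$\tp(v,y)$ the set $Y$ is the graph of an $A$-definable $C^1$ function.
Apply~\eqref{eq:chain} to that function.
\end{proof}

\begin{definition}
A \textbf{differential substructure} is a small set $D=\dcl(D)$, together with
a free set $I\subseteq D$, its \textbf{base}, such that $D\subseteq\scl(I)$ and
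$\partial_iD\subseteq D$ for every $i\in I$. A \textbf{differential map} on $D$
is an elementary map $\sigma:D\to B$ such that $\sigma I$ is free,
$\sigma D\subseteq\scl(\sigma I)$, and
\begin{equation}\label{eq:commute}
\sigma(\partial_iy)=\partial_{\sigma i}(\sigma y)
\end{equation}
for all $i\in I$ and $y\in D$.
\end{definition}

The image of a differential map is a differential substructure with
base~$\sigma I$, and the inverse map is differential. Lemma~\ref{lem:slope}
allows us to check both definitions on generators:

\begin{remark}\label{rem:generators}
Let $I$ be free and $E$ be small, with $I\subseteq E\subseteq\scl(I)$ and
$\partial_iE\subseteq\dcl(E)$ for every $i\in I$. Then $\dcl(E)$ is a
differential substructure with base~$I$. Let $\sigma$ be an elementary map on
$\dcl(E)$, with $\sigma I$ free and $\sigma E\subseteq\scl(\sigma I)$. If
\eqref{eq:commute} holds for every $y\in E$, then $\sigma$ is differential.
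\end{remark}

Given a small set~$X$, choose a basis $I\subseteq X$ of $X$ over~$A$. Let
$\pair X$ be the definable closure of $X$ together with all iterated
derivatives of its elements. It is a differential substructure, and it is
contained in $\scl(X)\cap\dcl^2(X)$. Theorem~\ref{thm:closure} will show that
it does not depend on~$I$.

\section{Types in dense pairs}

\begin{thm}\label{thm:types}
Every differential map extends to an automorphism.
\end{thm}

\begin{thm}\label{thm:closure}
For every small $X\subset B$, we have $\dcl^2(X)=\pair X$ and
$\acl^2(X)=\acl\pair X$.
\end{thm}

\subsection{Proof of Theorems~\ref{thm:types} and~\ref{thm:closure}}

\begin{lemma}\label{lem:extend}
Let $\sigma:D\to D'$ be a surjective differential map, and let $y,y'\in B$ be
such that $\sigma\cup\{y\mapsto y'\}$ is elementary. Its extension to
$\dcl(Dy)$ is differential in each of the following cases:
\begin{enumerate}
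\item[(a)] $y\in\cl(D)$;
\item[(b)] $y\in A$ and $y'\in A$;
\item[(c)] $y\notin\scl(D)$ and $y'\notin\scl(D')$.
\end{enumerate}
\end{lemma}
\begin{proof}
We apply Remark~\ref{rem:generators} to $E:=Dy$. In (a) and (b) we keep the
base $I$ of~$D$. In~(a), Lemma~\ref{lem:slope} computes the derivatives of $y$
and of $y'$ by the same formula. In~(b), all these derivatives are~$0$. In~(c)
we take the base~$Iy$. The new derivation is $0$ on $D$ and $1$ on~$y$, and the
old ones vanish on~$y$; the same holds for $D'$ and~$y'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:types}]
By Lemma~\ref{lem:constants}, differential maps preserve membership and
non-membership in~$A$. So it is enough to show that they form a back-and-forth
system. Since the family is closed under inverses, we only have to extend a
given $\sigma:D\to D'$ to a given $y\in B$. Let $q$ be the image of $\tp(y/D)$
under~$\sigma$.

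\Case1 $y\in\cl(D)$. Take any realisation of~$q$, and use
Lemma~\ref{lem:extend}(a).

\Case2 $y\in A\setminus\cl(D)$. By Remark~\ref{rem:realise}, $q$ has a
realisation in~$A$. Use~(b).

\Case3 $y\notin\scl(D)$. By the same remark, $q$ has a realisation outside
$\scl(D')$. Use~(c).

\Case4 $y$ is any other element of $\scl(D)$. Then $y\in\cl(Da)$ for some
$a\subset A$. Add the elements of $a$ by the first two cases, and then add $y$
by the first one.
\end{proof}

Applying Lemma~\ref{lem:extend} repeatedly to the identity map, we obtain:

\begin{corollary}\label{cor:cases}
Let $D$ be a differential substructure, and $y\equiv_Dy'$ be tuples. Then
$y\equiv^2_Dy'$ in each of the following cases:
\begin{enumerate}
\item[(a)] $y\subset\cl(D)$;
\item[(b)] $y$ and $y'$ are contained in~$A$;
\item[(c)] each of $y$ and $y'$ is independent over $\scl(D)$.
\end{enumerate}
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:closure}]
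Let $D:=\pair X$, so that $X\subseteq D\subseteq\dcl^2(X)$, and let
$y\in\acl^2(D)$. By Corollary~\ref{cor:cases}(c) and Remark~\ref{rem:realise},
an element outside $\scl(D)$ has infinitely many $\Ltwo$-conjugates over~$D$.
Hence $y\in\cl(Da)$ for some $a\subset A$, which we may take independent
over~$D$.

Choose realisations $a^1,a^2,\dots$ of $\tp(a/D)$ in~$A$, each independent over
$D$ and the preceding ones. By~(b), every set $\cl(Da^j)$ contains one of the
finitely many $\Ltwo$-conjugates of~$y$. So some conjugate lies in two of these
sets, and therefore in $\cl(D)$. Thus $y\in\cl(D)$. By~(a), the
$\Ltwo$-conjugates of $y$ over $D$ are exactly the realisations of $\tp(y/D)$.
Both equalities follow.
\end{proof}

\subsection{Quantifier elimination and open sets}

For each $\emptyset$-definable function $g:B^{n+l}\to B$, with $n\geq0$, let
$P_g(x,y)$ be the predicate ``$y\in g(x,A^l)$''. For $i\leq n$, consider the
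values $(\partial_ig)(x,t)$, where $t\in A^l$, $g(x,t)=y$, and the derivative
exists. Let $\Delta_{g,i}(x,y)$ be this value if there is exactly one, and $0$
otherwise. Let $\Lang^\partial$ consist of all the $P_g$ and $\Delta_{g,i}$,
and of the $\emptyset$-definable relations and functions of~$T$.

\begin{corollary}\label{cor:qe}
$\Td$ eliminates quantifiers in the language $\Lang^\partial$.
\end{corollary}
\begin{proof}
Let $\sigma:D\to D'$ be an isomorphism between small
$\Lang^\partial$-substructures of~$B$. Then $D=\dcl(D)$ and $\sigma$ is
elementary. By Lemma~\ref{lem:scl}, $y\in\scl(x)$ iff $P_g(x,y)$ holds for
some~$g$. Hence $\sigma$ sends a basis $I$ of $D$ over $A$ to a basis of $D'$
over~$A$. If $x\subseteq I$ and $P_g(x,y)$ holds, then
$\Delta_{g,i}(x,y)=\partial y/\partial x_i$, and likewise in~$D'$. So $\sigma$
is a differential map, and it extends to an automorphism. Since $\Td$ is
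complete, this suffices.
\end{proof}

The next lemma is a form of the open core theorem \cite{DMS,BH,F11}. We give
the short proof, because we need to control the parameters.

\begin{lemma}\label{lem:open}
Let $D$ be a differential substructure. An open or closed subset of $B^n$ which
is $\Ltwo$-definable over $D$ is definable over~$D$.
\end{lemma}
\begin{proof}
We may assume that the set, say~$O$, is open. By compactness, it is enough to
show that $b\in O$ and $b'\equiv_Db$ imply $b'\in O$. Choose $t\subset A$,
independent over~$Db$, with $b\in N_t\subseteq O$. By Remark~\ref{rem:realise}
there is $t'\subset A$ with $b't'\equiv_Dbt$. By Corollary~\ref{cor:cases}(b),
$t'\equiv^2_Dt$. Hence $b'\in N_{t'}\subseteq O$.
\end{proof}

\subsection{Ramakrishnan's conjecture}\label{sec:closure}

The conjecture states that, if $T$ is o-minimal, then for every~$X$
\begin{equation}\label{eq:conj}
\acl^2(X)=\acl\bigl(X\cup(\acl^2(X)\cap A)\bigr).
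\end{equation}
It holds for real closed fields. To see this, let $b$ be a finite tuple, and
$K\subseteq A$ be the field of definition of the ideal of $b$ over~$A$. Then
$K\subseteq\dcl^2(b)$, and by implicit differentiation all iterated derivatives
of $b$ lie in $K(b)$. Now apply Theorem~\ref{thm:closure}.

\begin{thm}
Let $T$ be the theory of a polynomially bounded o-minimal expansion of the real
field, in which every real number is named and the restriction of $\log$ to
$[1,2]$ is definable; for instance, the theory of $\R_{\mathrm{an}}$. Then
\eqref{eq:conj} fails for a set $X$ with two elements.
\end{thm}
\begin{proof}
Consider the conditions
\begin{equation}\label{eq:growth}
v>n,\qquad u>v^n,\qquad x>u^n\qquad(n\in\N).
\end{equation}
Polynomial bounds are uniform in definable families \cite{miller}. So, if
$w>\dcl(S)$, then the powers of $w$ are cofinal in $\dcl(Sw)$. Thus
\eqref{eq:growth} says that $v>\dcl(\emptyset)$, $u>\dcl(v)$, and
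$x>\dcl(u,v)$, and it determines a complete type $p$ of rank~$3$. By
compactness, each formula of $p$ holds at $(r,\log r,\log\log r)$ for all large
$r\in\R$.

Let $(a_1,a_2,a_3)\in A^3$ realise~$p$. Choose $x\notin A$ with $a_1<x<2a_1$,
and put
\[
u:=a_2+\log(x/a_1),\qquad v:=a_3+\log(u/a_2).
\]
Then $(x,u,v)$ realises~$p$, both $u$ and $v$ lie in $\scl(x)$, and
\[
\frac{\partial u}{\partial x}=\frac1x,\qquad
\frac{\partial v}{\partial x}=\frac1{xu}.
\]
Let $X:=\{x,v\}$. By Theorem~\ref{thm:closure} and
Remark~\ref{rem:generators}, $\acl^2(X)=\dcl(x,u,v)$.

Assume that $H(x,u,v)\in A$, where $H$ is $\emptyset$-definable. Then $H$ is
$C^1$ near $(x,u,v)$, and by \eqref{eq:chain} we have, at that point,
\[
\partial_1H+\frac{\partial_2H}{x}+\frac{\partial_3H}{xu}=0 .
\]
Both facts are expressed by a formula of~$p$. Hence $H(r,\log r,\log\log r)$ is
eventually equal to a real constant~$c$. So the formula $H\neq c$ is not
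in~$p$, and $H(x,u,v)=c$. Therefore $\acl^2(X)\cap A=\R$, and the right-hand
side of \eqref{eq:conj} is $\dcl(x,v)$. It does not contain~$u$, because $p$
has rank~$3$.
\end{proof}

\section{Imaginaries}

Let $C$ be a flat of finite rank~$n$, $x$ be a chart of~$C$, and $z\in C^m$.
The \textbf{$k$-jet} of $z$ in the chart $x$ is
\[
J^k_x(z):=\sum_{|\alpha|\leq k}\frac1{\alpha!}
\frac{\partial^\alpha z}{\partial x^\alpha}\,\varepsilon^\alpha .
\]
It is an $m$-tuple of polynomials in
$\varepsilon=(\varepsilon_1,\dots,\varepsilon_n)$, which we identify with its
tuple of coefficients.

For $k\geq1$, let $G^k_n$ be the group of $n$-tuples of polynomials over $B$ of
degree at most~$k$, without constant term and with invertible linear part. The
group operation is composition, truncated in degree~$k$. For charts $x$ and
$x'$ of~$C$, put $j(x',x):=J^k_x(x')-x'$. By Lemma~\ref{lem:constants}, this is
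an element of~$G^k_n$. The chain rule gives
\begin{equation}\label{eq:jets}
J^k_x(z)=J^k_{x'}(z)\circ j(x',x),\qquad
j(x'',x)=j(x'',x')\,j(x',x).
\end{equation}

The following is the classical definition of a field of geometric objects (see
\cite{KMS}), with $C$ in the place of a germ of a manifold.

\begin{definition}
A \textbf{species} of order $k$ in rank $n$ is a $\emptyset$-definable set $F$
in $B^{\mathrm{eq}}$, with a $\emptyset$-definable action of~$G^k_n$. A
\textbf{geometric object} of species $F$ consists of a flat $C$ of rank~$n$ and
a map $\gamma$ from the charts of $C$ to $F\cap\dcl^{\mathrm{eq}}(C)$, such
that
\[
\gamma(x')=j(x',x)\cdot\gamma(x)
\]
for all charts $x$ and~$x'$. An automorphism $\sigma$ sends it to the object on
$\sigma C$ given by $(\sigma\gamma)(\sigma x):=\sigma(\gamma(x))$.
\end{definition}

Notice that species are defined in~$T$, without the predicate. An object is
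determined by one chart and its value in that chart. The objects of rank~$0$
are the elements of~$A^{\mathrm{eq}}$.

\begin{thm}\label{thm:main}
For every imaginary $e$ of $\pair{B,A}$ there is a geometric object $\gamma$
such that an automorphism fixes $e$ iff it fixes~$\gamma$.
\end{thm}

The proof is in \S\ref{sec:proof}.

\begin{examples}
Let $b\notin A$ and $C:=\scl(b)$. Write $b',b'',\dots$ for the derivatives of
$b$ in a variable chart of~$C$. By Lemma~\ref{lem:constants}, each imaginary on
the left has the same stabiliser as the object on the right.
\[
\begin{array}{l@{\qquad}l}
b+A & \text{the form } b'\\
A^*b & \text{the form } b'/b\\
A^*b+A & \text{the connection } b''/b'\\
\mathrm{PGL}_2(A)\cdot b & \text{the projective structure }
 b'''/b'-\tfrac32(b''/b')^2
\end{array}
\]
If $B$ is ordered, then $A^{>0}b+A$ corresponds to the connection together with
an orientation, the sign of~$b'$.
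\end{examples}

\subsection{Supports}

\begin{proposition}\label{prop:support}
Let $e$ be an imaginary of $\pair{B,A}$. There is a unique flat $C$ of finite
rank such that $e$ is $\Ltwo$-definable over~$C$, and $\sigma C=C$ for every
automorphism $\sigma$ fixing~$e$. It is the least flat over which $e$ is
$\Ltwo$-definable.
\end{proposition}

We call $C$ the \textbf{support} of~$e$. The proof needs two lemmas on
intersections of flats.

\begin{lemma}\label{lem:descend}
Let $C_0\subseteq C_1\cap C_2$ be flats, with $C_1$ and $C_2$ independent
over~$C_0$. If $e$ is $\Ltwo$-definable over $C_1$ and over~$C_2$, then it is
$\Ltwo$-definable over~$C_0$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:scl}, we can write $e=f(u)$, where $f$ is $\Ltwo$-definable
over a finite tuple $c\subset C_0$, and $u\subset C_2$ is independent
over~$C_0$. Then $u$ is independent over~$C_1$. Let $D\subset C_1$ be a
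differential substructure which contains $c$ and over which $e$ is
$\Ltwo$-definable. By Lemmas \ref{lem:box} and~\ref{lem:generic}, there is
$t\subset A$ such that all points of $N_t$ realise $\tp(u/D)$. By
Corollary~\ref{cor:cases}(c),
\[
f(u')=e\quad\text{for every $u'\in N_t$ independent over }\scl(D).
\]
Let $\sigma$ be an automorphism fixing~$ct$. Then $f(u')=\sigma e$ for every
$u'\in N_t$ independent over $\scl(\sigma D)$. Some $u'\in N_t$ is independent
over $\scl(D\cup\sigma D)$, and so $\sigma e=e$. Thus $e$ is $\Ltwo$-definable
over $ct\subset C_0$.
\end{proof}

\begin{lemma}\label{lem:meet}
Let $C_1$ and $C_2$ be flats, and $z$ be a tuple such that
\[
\rk(z/C_1)=\rk(z/C_2)=\rk(z/C_1C_2)=r .
\]
Then $\rk(z/C_1\cap C_2)=r$.
\end{lemma}
\begin{proof}
Let $C_0:=C_1\cap C_2$, and $u\subseteq z$ be a basis of $z$ over $C_1C_2$.
Then $u$ is also a basis of $z$ over each~$C_i$. So $z=g_1(u)=g_2(u)$, where
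$g_i$ is a $C_i$-definable map on~$B^r$. By Lemma~\ref{lem:generic}, $g_1=g_2$
on a box $N$ around~$u$. Hence
\[
g_1(a)\subset C_0\quad\text{for every }a\in N\cap A^r .
\]
Write $g_1=h(-,s)$, where $h$ is $C_0$-definable and $s\subset C_1$ is
independent over~$C_0$. For $a\in N\cap A^r$, the map $h(a,-)$ is
$C_0$-definable and its value at $s$ lies in~$C_0$. By
Lemma~\ref{lem:generic}(3), it is constant near~$s$.

Let $Z$ be the set of all $v\in B^r$ such that $h(v,-)$ is not constant
near~$s$. It is $C_1$-definable and misses $N\cap A^r$. Since $A$ is dense, $Z$
is not a neighbourhood of~$u$, and therefore $u\notin Z$. Choose $s_0\subset A$
so close to $s$ that $h(u,s_0)=h(u,s)=z$. Then $z\subset\dcl(C_0u)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:support}]
Choose a flat $C$ of least rank $n$ over which $e$ is $\Ltwo$-definable; $n$ is
finite. Let $\mathcal C$ be the orbit of $C$ under the automorphisms
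fixing~$e$. Choose $C'\in\mathcal C$ with $r:=\rk(C'/C)$ maximal. Since $C$ and
$C'$ have the same rank, we also have $\rk(C/C')=r$. We will show that $r=0$,
so that $\mathcal C=\{C\}$.

Let $D\subset C'$ be a differential substructure which contains a chart of $C'$
and over which $e$ is $\Ltwo$-definable. Let $u$ be a basis of $C$ over~$C'$.
By Remark~\ref{rem:realise} and Corollary~\ref{cor:cases}(c), there is an
automorphism $\tau$, fixing $D$ pointwise, such that $\tau u$ is independent
over~$CC'$. Put $C'':=\tau C$. Then $C''\in\mathcal C$, $\rk(C'/C'')=r$, and
$C''$ is independent from $C$ over~$C'$. In particular,
\[
C_0:=C\cap C''\subseteq C' .
\]
By maximality, $\rk(C''/C)\leq r$. Therefore
\[
\rk(C'/CC'')=\rk(CC'C''/A)-\rk(CC''/A)\geq(n+2r)-(n+r)=r .
\]
So $C'$ has rank $r$ over each of $C$, $C''$, and~$CC''$. By
Lemma~\ref{lem:meet}, applied to a chart of~$C'$, it has rank $r$ over~$C_0$.
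Thus $C$ and $C'$ are independent over~$C_0$. By Lemma~\ref{lem:descend}, $e$
is $\Ltwo$-definable over~$C_0$. The minimality of $n$ gives
$C=C_0\subseteq C'$, and $r=0$.

Finally, let $C$ be any flat of finite rank which is invariant under the
automorphisms fixing~$e$. Let $e$ be $\Ltwo$-definable over a flat~$C_1$, and
hence over a differential substructure $D\subset C_1$. An element of
$C\setminus C_1$ could be moved outside $C$ by an automorphism fixing~$D$,
again by Remark~\ref{rem:realise} and Corollary~\ref{cor:cases}(c). So
$C\subseteq C_1$. This proves uniqueness and the last assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $C$ be the support of~$e$, $n$ be its rank, and $x$ be a chart of~$C$.
Write $e=f(x,a)$, where $a\subset A$ and $f$ is $\Ltwo$-definable without
parameters. Let $m$ be the length of~$xa$. Put $D:=\dcl(xa)$; it is a
differential substructure with base~$x$.

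By Proposition~\ref{prop:support}, every realisation of $\tp^2(xa/e)$ lies
in~$C^m$. By Lemma~\ref{lem:scl}, $C^m$ is the union of the sets $g(x,A^l)$,
where $l\in\N$ and $g:B^{n+l}\to B^m$ is $\emptyset$-definable. This union is
directed, since several maps can be merged by means of an extra argument. By
compactness there are one such map $g$ and a set $X\ni xa$, $\Ltwo$-definable
over~$e$, such that
\begin{equation}\label{eq:X}
X\subseteq g(x,A^l)\subseteq C^m,\qquad f(X)=\{e\}.
\end{equation}
Put $k:=l+1$.

\begin{claim}\label{cl:finite}
If $z\in X$, $z'\in C^m$, and $J^k_x(z)\equiv_DJ^k_x(z')$, then $z'\in X$.
\end{claim}

Write $z=g(x,t)$ with $t\in A^l$. All derivatives of $z$ lie in $\dcl(xt)$.
Hence the numbers $\rho_p:=\rk(J^p_x(z)/D)$ satisfy
$0\leq\rho_0\leq\dots\leq\rho_{l+1}\leq l$, and $\rho_p=\rho_{p+1}$ for some
$p\leq l$. Put
\[
E_0:=D\cup J^p_x(z),\qquad E:=D\cup J^{p+1}_x(z).
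\]
Let $\tau$ be the elementary map on $\dcl(E)$ which fixes $D$ and sends
$J^{p+1}_x(z)$ to $J^{p+1}_x(z')$. For $y\in E_0$, the definition of jets gives
$\partial_iy\in\dcl(E)$ and $\tau\partial_iy=\partial_i\tau y$. Since
$E\subseteq\cl(E_0)$, Lemma~\ref{lem:slope} gives the same for every $y\in E$.
By Remark~\ref{rem:generators}, $\tau$ is a differential map, and by
Theorem~\ref{thm:types}, $z\equiv^2_Dz'$. The claim follows, because $X$ is
$\Ltwo$-definable over~$D$.

\medskip
We now define~$\gamma$. The group $G^k_n$ acts on the space of $m$-tuples of
polynomials of degree at most~$k$, by $j\cdot Q:=Q\circ j^{-1}$, truncated in
degree~$k$. Each $j$ acts as a linear homeomorphism. For a chart $x'$ of~$C$,
let $Y_{x'}$ be the topological closure of $J^k_{x'}(X)$. By~\eqref{eq:jets},
\[
Y_{x'}=j(x',x)\cdot Y_x .
\]
The set $J^k_x(X)$ consists of the Taylor polynomials at $x$ of the maps
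$g(-,t)$, where $t\in A^l$ and $g(x,t)\in X$. So it is $\Ltwo$-definable
over~$D$. By Lemma~\ref{lem:open}, $Y_x$ is definable over~$D$. Write
$Y_x=Z_d$, where $(Z_s)_s$ is a $\emptyset$-definable family and $d\subset D$.

Let $F$ be the set of canonical parameters of the $\emptyset$-definable family
$(j\cdot Z_s)_{j,s}$. The group $G^k_n$ acts on~$F$, so $F$ is a species. Let
$\gamma(x')\in F$ be the canonical parameter of~$Y_{x'}$. It is definable over
$d$ and the coefficients of $j(x',x)$, all of which lie in~$C$. Thus $\gamma$
is a geometric object on~$C$.

Let $\sigma$ be an automorphism with $\sigma C=C$. Since $\sigma$ is a
homeomorphism and respects jets, $\sigma Y_x$ is the closure of
$J^k_{\sigma x}(\sigma X)$. We have $\sigma\gamma=\gamma$ iff
$\sigma Y_x=Y_{\sigma x}$. Applying $j(x,\sigma x)$ to both sides, we get
\begin{equation}\label{eq:fix}
\sigma\gamma=\gamma\iff
J^k_x(\sigma X)\text{ and }J^k_x(X)\text{ have the same closure.}
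\end{equation}

\begin{claim}
If $\sigma e=e$, then $\sigma\gamma=\gamma$.
\end{claim}

In this case $\sigma C=C$ and $\sigma X=X$, so \eqref{eq:fix} applies.

\begin{claim}
If $\sigma\gamma=\gamma$, then $\sigma e=e$.
\end{claim}

Here $\sigma C=C$, because $C$ is part of the object. By
Corollary~\ref{cor:onetype}, there is a box $O$ which meets~$Y_x$, such that
all points of $Y_x\cap O$ have the same type over~$D$. By~\eqref{eq:fix}, both
$J^k_x(X)$ and $J^k_x(\sigma X)$ are dense subsets of~$Y_x$. So there are
$z\in X$ and $z'\in\sigma X\subseteq C^m$ whose $k$-jets lie in $Y_x\cap O$. By
Claim~\ref{cl:finite}, $z'\in X$. By~\eqref{eq:X}, $f$ has the value $e$ on $X$
and the value $\sigma e$ on~$\sigma X$. Hence $e=f(z')=\sigma e$.

This completes the proof of Theorem~\ref{thm:main}.\qed

\subsection{Jet sorts}

The geometric objects of a given species need not form an interpretable set,
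because changes of chart range over all $A$-definable maps. For the objects
which come from imaginaries, one definable family of changes of chart is
enough.

\begin{definition}
Let $F$ be a species of order $k$ in rank~$n$, and $h:B^{n+l}\to B^n$ be
$\emptyset$-definable. On $B^n\times F$, write $(x,c)\sim_h(x',c')$ if there is
$t\in A^l$ such that $h(-,t)$ sends $x$ to~$x'$, it is $C^k$ near $x$ with
invertible derivative at~$x$, and the element of $G^k_n$ given by its Taylor
polynomial at $x$ sends $c$ to~$c'$. A \textbf{jet sort} is a quotient
$S/{\sim_h}$, where $S\subseteq B^n\times F$ is $\Ltwo$-definable without
parameters and $\sim_h$ is an equivalence relation on~$S$.
\end{definition}

\begin{corollary}\label{cor:sorts}
Every imaginary of $\pair{B,A}$ is interdefinable with an element of a jet
sort. Over any chart of its support, it is interdefinable with an element
of~$B^{\mathrm{eq}}$.
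\end{corollary}
\begin{proof}
Keep the notation of \S\ref{sec:proof}, and let $h$ consist of the first $n$
components of~$g$. An automorphism which fixes $x$ fixes $\gamma$ iff it fixes
$c:=\gamma(x)$. This proves the second assertion. In particular $e=\Phi(x,c)$,
where $\Phi$ is $\Ltwo$-definable without parameters.

Let $q:=\tp^2(x,c)$, and let $(x',c')=\sigma(x,c)$ be any realisation of~$q$.
Then $c'=(\sigma\gamma)(x')$ and $\Phi(x',c')=\sigma e$. If $\sigma e=e$, then
$x'\in h(x,A^l)$ by~\eqref{eq:X}, and $c'=\gamma(x')=j(x',x)\cdot c$; so
$(x,c)\sim_h(x',c')$. Conversely, if $(x,c)\sim_h(x',c')$, then the free tuple
$x'$ is a chart of~$C$, and $c'=\gamma(x')$; so $\sigma\gamma=\gamma$ and
$\sigma e=e$.

By homogeneity, two realisations of $q$ are related by $\sim_h$ iff they have
the same image under~$\Phi$. By compactness, the same holds on some set
$S\in q$. Then $S/{\sim_h}$ is a jet sort, and $e$ is interdefinable with the
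class of $(x,c)$.
\end{proof}

The order cannot be bounded, even in rank~$2$.

\begin{proposition}\label{prop:order}
Let $k\geq1$ and let $(x,y)$ be a free pair of elements. Let $e$ be the
imaginary formed by $x$ and the coset $y+A+Ax+\dots+Ax^k$. Then no geometric
object of order at most $k$ has the same stabiliser as~$e$.
\end{proposition}
\begin{proof}
Assume that $\gamma$ is such an object; we may regard it as being of order~$k$.
Both its flat and $\scl(x,y)$ have the two properties of
Proposition~\ref{prop:support}, so they are equal. Write
$\gamma(x,y)=\Gamma(x,y)$, where $\Gamma$ is definable over a finite tuple
$a\subset A$.

Let $P\in A[Z]$ have degree at most $k+1$ and coefficients close enough to~$0$.
Then $(x,y+P(x))$ is free and realises $\tp(xy/a)$. By
Corollary~\ref{cor:cases}(c), some automorphism $\sigma_P$ fixes $a$ and sends
$(x,y)$ to $(x,y+P(x))$. Since $x$ is transcendental over~$A$, $\sigma_P$ fixes
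$e$ iff $\deg P\leq k$. On the other hand, $\sigma_P$ fixes $\gamma$ iff
\begin{equation}\label{eq:order}
\Gamma\bigl(x,y+P(x)\bigr)=j_P\cdot\Gamma(x,y),
\end{equation}
where $j_P\in G^k_2$ is given by the Taylor polynomial at $(x,y)$ of the map
$(v,w)\mapsto(v,w+P(v))$.

Condition \eqref{eq:order} makes sense for every $P\in B[Z]$, and it depends
only on $P$ modulo $(Z-x)^{k+1}$. The polynomials of degree at most $k$ which
satisfy it form an $axy$-definable set $W\subseteq B^{k+1}$. This set contains
$N\cap A^{k+1}$, for some box $N$ around~$0$. By Lemma~\ref{lem:generic}(1) and
the density of~$A$, it contains every point of $N$ which is independent
over~$axy$.

Choose $P\in A[Z]$ of degree $k+1$, with coefficients independent over $axy$
and very close to~$0$. Let $\lambda$ be its leading coefficient. Then
$P-\lambda(Z-x)^{k+1}$ is a point of $N$ which is independent over~$axy$, so it
lies in~$W$. Hence $\sigma_P$ fixes $\gamma$ but not~$e$, a contradiction.
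\end{proof}

Our proofs use the topology and the smoothness of~$T$. They do not cover all
theories with an existential matroid. In particular they do not apply with
$\Td$ in the place of~$T$, since $\Td$ is not d-minimal.

\begin{question}
Does Theorem~\ref{thm:main} extend to the dense tuples of \cite{F11}, if the
species are taken from the theory of tuples with one predicate fewer?
\end{question}

\end{document}
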